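\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{H\"older regularity of harmonic measures on foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every harmonic measure of a compact smooth foliation without transverse invariant measure is transversally H\"older, in any dimension and codimension. This follows from a uniform exponential bound on the mass of Bowen balls, which holds for laminations with no transverse regularity. We also show that a harmonic measure of transverse dimension zero is always completely invariant. For transversely conformal foliations we obtain a lower bound on the dimension with the best possible constant.
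\end{abstract}

\section{Introduction}

A foliation of a compact manifold need not have a transverse measure invariant under holonomy. Garnett \cite{Garnett} showed that an ergodic theory is available nonetheless. One runs Brownian motion along the leaves and studies its stationary laws, the \emph{harmonic measures}. These always exist, and in a flow box they take the form
\[
dm=h(z,y)\,d\vol_y(z)\,d\nu(y),
\]
where $h(\cdot,y)$ is a positive harmonic function on the plaque labelled by $y$. Thus $m$ is smooth along the leaves. The diffusion is completely degenerate in the transverse direction, and elliptic theory says nothing about $\nu$. A compact leaf, for instance, produces an atom. The problem we address is whether invariant measures are the only obstruction to a bound
\begin{equation}\label{holder}
\nu(B(y,r))\le Cr^{\alpha}\qquad\text{for all $y$ and all $r>0$.}
\end{equation}

The corresponding problem for products of independent random maps is well understood. Guivarc'h \cite{Guivarch} proved (\ref{holder}) for the stationary measure of a strongly irreducible, proximal random matrix product. Gorodetski, Kleptsyn and Monakov \cite{GKM} proved it for all stationary measures of random diffeomorphisms of a closed manifold, assuming only a moment condition and the absence of a common invariant measure. Monakov \cite{Monakov} obtained logarithmic versions under weaker hypotheses. The method of \cite{GKM} is to compare the energy
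\begin{equation}\label{energy}
\iint \dist(y,y')^{-s}\,d\nu(y)\,d\nu(y')
\end{equation}
with a squared $L^2$ norm. Averaging over the maps must then decrease large energies, since otherwise an invariant measure appears in the limit.

For foliations, the known results mostly concern conformal holonomy. In that setting Deroin and Kleptsyn \cite{DK} proved that a minimal set without invariant measure has a unique harmonic measure and a negative Lyapunov exponent. In complex surfaces, Deroin and Dupont \cite{DD} and Deroin, Dupont and Kleptsyn \cite{DDK} related the transverse dimension to entropy and Lyapunov exponents. Dimension formulae describe typical points and do not give the uniform bound (\ref{holder}). A suspension can be reduced to a random walk by the discretisation of Lyons and Sullivan \cite{LS}. For general foliations (\ref{holder}) was, to our knowledge, open.

The main obstacle is that the holonomy maps met by a Brownian path are only locally defined, and their law depends on the current position. Such dependence can destroy the conclusion. Adding a smooth leafwise drift to the Laplacian may create a stationary measure carried by one leaf, even when there is no invariant measure (Remark \ref{drift}). A proof therefore has to distinguish Brownian motion from other leafwise diffusions. Ours uses reversibility along each leaf, through two observations.

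\begin{enumerate}
\item If there is no invariant measure, a continuous functional of the path detects the direction of time, with an exponentially small probability of error.
\item A path which ends very close to a prescribed plaque, when read backwards, has the same itinerary through the flow boxes as a path issued from that plaque. If the starting point is also prescribed, the itinerary has to be likely in both directions of time, which the first observation forbids. To make this comparison we code paths by a greedy partition. The length of the code has a better-than-exponential tail, and this outweighs the exponential number of itineraries.
\end{enumerate}

Comparing a forward with a backward martingale is a classical device, due to Lyons and Zheng \cite{LZ}; see also Peyre's proof of Carne's bound \cite{Peyre}. Greedy partitions were used for integrability estimates in \cite{CLL}, and the tail bound we need is proved by the Laplace transform argument of Cass and Ogrodnik \cite{CO}.

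Our main result, Theorem \ref{main}, applies to any compact lamination without transverse invariant measure. It states that leafwise Brownian motion satisfies
\[
\PP_x\bigl(X_t\in A_n(y,\varepsilon)\bigr)\le C\bigl(e^{-cn}+e^{-ct}\bigr)
\]
uniformly in $x$ and $y$, where $A_n(y,\varepsilon)$ is the tube over a Bowen ball of order $n$ of the holonomy pseudogroup. For Lipschitz holonomy this gives (\ref{holder}). The transversals may be arbitrary locally compact metric spaces. The estimate also strengthens the theorem of Ghys, Langevin and Walczak \cite{GLW} that the absence of an invariant measure forces positive geometric entropy: the local entropy of every harmonic measure is bounded away from zero at every point.

We prove two further results. Theorem \ref{single} allows invariant measures to exist. For Lipschitz holonomy it shows that an ergodic harmonic measure either comes from an invariant measure or has positive transverse dimension. Theorem \ref{conformal} treats conformal holonomy, which includes codimension one. It shows that (\ref{energy}) is finite whenever
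\[
s<2\sqrt{\lambda}/\kappa ,
\]
where $\lambda$ is a spectral constant of the foliation and $\kappa$ bounds the rate of transverse expansion. The factor $2$ is optimal in every codimension. Foliations with singularities are not considered.

Section \ref{lam} fixes notation for laminations and their holonomy. Section \ref{bm} recalls leafwise Brownian motion and constructs the coding of its paths. Section \ref{rev} contains the time reversal estimate, from which the two general theorems are deduced in Section \ref{reg}. The conformal case is treated in Section \ref{conf} by a separate energy argument.

\section{Laminations and holonomy}\label{lam}

We refer to \cite{CC} for background. Throughout, $(M,\dist)$ is a compact metric space laminated by $d$-dimensional leaves without boundary. A flow box is an open set identified with $D\times T$, where $D\subset\R^d$ is an open ball centred at $0$ and $T$ is a locally compact metric space. A function of $(z,y)\in D\times T$ is of class $C^{\infty,0}$ if all its derivatives in $z$ exist and are continuous in $(z,y)$. Changes of coordinates have the local form $(z,y)\mapsto(z'(z,y),y'(y))$, with $z'$ of this class. Smooth foliations of closed manifolds are examples, as are their closed saturated subsets.

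We fix a $C^{\infty,0}$ Riemannian metric on the leaves. The symbols $\nabla$, $\Div$, $\Delta$, $\vol$ and $\dist_L$ refer to this metric, and $\mathcal V$ denotes the space of $C^{\infty,0}$ vector fields tangent to the leaves. A path is \emph{leafwise} if it is continuous for the topology of a leaf.

We also fix a finite regular atlas $U_i\simeq D_i\times T_i$, $i\in I$, with projections $\pi_i:U_i\to T_i$. Thus each $U_i$ is a relatively compact sub-box of a larger flow box, and a plaque of $U_i$ meets at most one plaque of $U_j$. There are homeomorphisms between open sets
\[
\gamma_{ji}:\pi_i(U_i\cap U_j)\to\pi_j(U_i\cap U_j),\qquad \pi_j=\gamma_{ji}\circ\pi_i\ \text{ on }U_i\cap U_j .
\]
We say that the holonomy is Lipschitz, or H\"older, if all the $\gamma_{ji}$ are. A smooth foliation has an atlas with Lipschitz holonomy. Let $V\ge1$ bound the volumes of the plaques. Let $(\theta_i)$ be a $C^{\infty,0}$ partition of unity with compact supports $K_i\subset U_i$. Choose $\rho>0$ so that the closed $2\rho$-neighbourhood $K_i^+$ of $K_i$ lies in $U_i$ for every $i$.

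A \emph{word} from $i_0$ to $i_l$ is a sequence $w=(i_0,\dots,i_l)$ in $I$, and its length is $|w|=l$. We put $\gamma_w=\gamma_{i_li_{l-1}}\circ\dots\circ\gamma_{i_1i_0}$ on its natural domain, with $\gamma_w=\mathrm{id}$ if $l=0$. This map is injective. A word ending at $j$ and a word starting at $j$ are concatenated by merging the common letter, so that lengths add.

\begin{definition}
For $y\in T_i$, the \emph{Bowen ball} $B_n(y,\varepsilon)$ consists of the $y'\in T_i$ such that $\dist(\gamma_wy,\gamma_wy')\le\varepsilon$ whenever $|w|\le n$ and $\gamma_w$ is defined at both points. The tube over it is
\[
A_n(y,\varepsilon)=K_i\cap\pi_i^{-1}B_n(y,\varepsilon).
\]
The \emph{transverse marginals} of a finite measure $m$ on $M$ are $m_i=(\pi_i)_*(m|_{K_i})$. We call $m$ \emph{transversally $\alpha$-H\"older} if there is a constant $C$ with $m_i(B(y,r))\le Cr^\alpha$ for all $i$, $y\in T_i$ and $r>0$.
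\end{definition}

For $\omega\in C([0,t],M)$ and $w=(i_0,\dots,i_l)$, set
\[
e_w(\omega)=\inf_{0=s_0\le s_1\le\dots\le s_{l+1}=t}\ \max_{0\le r\le l}\ \sup_{s\in[s_r,s_{r+1}]}\dist(\omega_s,K_{i_r}).
\]
This function is $1$-Lipschitz for the uniform distance. We say that $\omega$ \emph{follows} $w$ if $e_w(\omega)<2\rho$. The property is preserved when paths and words are concatenated.

\begin{lemma}\label{shadow}
There is $\varepsilon_0>0$ with the following property. Let a leafwise path $\omega:[0,t]\to M$ follow $w=(i_0,\dots,i_l)$, and put $y'=\pi_{i_0}(\omega_0)$. Then $\gamma_wy'=\pi_{i_l}(\omega_t)$. If also $y'\in B_n(y,\varepsilon)$ with $n\ge l$ and $\varepsilon\le\varepsilon_0$, then for every initial segment $v$ of $w$ the map $\gamma_v$ is defined at $y$, and $\dist(\gamma_vy,\gamma_vy')\le\varepsilon$.
\end{lemma}

\begin{proof}
Choose times with $\omega([s_r,s_{r+1}])\subset K^+_{i_r}$. This piece of the path lies in a single plaque, say $y_r'\in T_{i_r}$. Looking at time $s_{r+1}$, we get for $r<l$
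\[
y'_r\in\pi_{i_r}(K^+_{i_r}\cap K^+_{i_{r+1}}),\qquad y'_{r+1}=\gamma_{i_{r+1}i_r}y'_r .
\]
This proves the first claim. Choose $\varepsilon_0$ so that, for all $i,j$, the closed $\varepsilon_0$-neighbourhood of the compact set $\pi_i(K_i^+\cap K_j^+)$ lies in the domain of $\gamma_{ji}$. If $\gamma_{(i_0,\dots,i_r)}y$ is defined, it is within $\varepsilon$ of $y'_r$ by the definition of the Bowen ball, so the next map can be applied to it. The second claim follows by induction.
\end{proof}

A \emph{transverse invariant measure} is a family of Radon measures $\nu_i$ on $T_i$, not all zero, which is preserved by the $\gamma_{ji}$. A measure on $M$ is \emph{completely invariant} if it equals $d\vol_y\,d\nu_i(y)$ on each $U_i$ for such a family. The next lemma is a form of Sullivan's duality \cite{Sullivan}.

\begin{lemma}\label{duality}
A probability measure $m$ on $M$ is completely invariant if and only if $\int\Div W\,dm=0$ for all $W\in\mathcal V$. There is no transverse invariant measure if and only if some $W\in\mathcal V$ satisfies $\Div W\ge1$ on $M$.
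\end{lemma}

\begin{proof}
A completely invariant measure annihilates each $\Div(\theta_iW)$, by the divergence theorem on plaques. Conversely, suppose that $m$ annihilates divergences, and write $d\vol_y=J(z,y)\,dz$ in $U_i$. Then all $z$-derivatives of the measure $J^{-1}m$ vanish, so $J^{-1}m=dz\otimes\nu_i$ for some $\nu_i$. Comparing the expressions for $m$ on $U_i\cap U_j$ shows that $(\nu_i)$ is invariant.

If the subspace $\Div\mathcal V$ of $C(M)$ misses the open cone of strictly positive functions, the Hahn--Banach theorem gives a probability measure annihilating it. If it meets the cone, no such measure exists. This proves the second statement.
\end{proof}

\begin{example}[The weak stable foliation]\label{stable}
Let $\Gamma$ be the fundamental group of a closed hyperbolic manifold of dimension $q+1$, and let $M=\Gamma\backslash(\mathbb H^{q+1}\times S^q)$ be foliated by the images of $\mathbb H^{q+1}\times\{\xi\}$. The gradients of the Busemann functions $\mathfrak b_\xi$ define a field $Z\in\mathcal V$ with $|Z|=1$ and $\Div Z=q$. Hence there is no transverse invariant measure.
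\end{example}

\section{Leafwise Brownian motion}\label{bm}

Let $\PP_x$ be the law of the diffusion $(X_t)$ with generator $\Delta$ on the leaf through $x$, started at $x$. We use the following standard facts.

The leaves are complete and have uniformly bounded geometry. Hence the diffusion does not explode, and its symmetric transition density satisfies
\begin{equation}\label{gauss}
p_1(a,b)\le C_0\exp\bigl(-\dist_L(a,b)^2/C_0\bigr),
\end{equation}
with $C_0$ independent of the leaf \cite{CLY}.

The diffusion defines a Feller semigroup on $C(M)$; see \cite{Garnett,Candel}. Consequently $x\mapsto\PP_x$ is weakly continuous on $C([0,t],M)$ for every $t$, by \cite[Chapter 4, Theorem 2.5]{EK} and the continuity of paths. In particular the family $(\PP_x)$ is tight, and
\begin{equation}\label{short}
\lim_{t\to0}\ \sup_{x\in M}\PP_x\Bigl(\sup_{s\le t}\dist(X_s,x)\ge r\Bigr)=0\qquad\text{for every }r>0 .
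\end{equation}

A \emph{harmonic measure} is a stationary probability measure of the diffusion. It is \emph{ergodic} if the corresponding stationary process is ergodic. By \cite{Garnett,Candel}, a harmonic measure has in each flow box the form
\begin{equation}\label{local}
dm=h_i(z,y)\,d\vol_y(z)\,d\nu_i(y),
\end{equation}
where $h_i$ is Borel, and is positive and harmonic on each plaque.

\subsection{Coding paths by words}

For a continuous path $\omega$ in $M$, define the greedy times and their number by
\[
\sigma_0=0,\qquad \sigma_{l+1}=\inf\{s\ge\sigma_l:\dist(\omega_s,\omega_{\sigma_l})\ge\rho\},\qquad N_t(\omega)=\max\{l:\sigma_l\le t\}.
\]
Suppose that $\omega_0\in K_i$ and $\omega_t\in K_j$. Take $i_0=i$, choose $i_l$ with $\omega_{\sigma_l}\in K_{i_l}$ for $1\le l\le N_t$, and append the letter $j$. This gives a word $w$ from $i$ to $j$ with
\begin{equation}\label{greedy}
e_w(\omega)\le\rho,\qquad |w|=N_t(\omega)+1 .
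\end{equation}
The tail of $N_t$ is estimated as in \cite{CO}.

\begin{lemma}\label{tail}
For all $t>0$ and $b\in(0,1)$ there is a constant $C$ such that $\sup_x\PP_x(N_t\ge l)\le Cb^l$ for all $l\ge0$.
\end{lemma}

\begin{proof}
For $r,s>0$ we have $\E_xe^{-r\sigma_1}\le\PP_x(\sigma_1\le s)+e^{-rs}$. By (\ref{short}) we may choose $s$, and then $r$, so that this is at most $b$ for every $x$. The strong Markov property gives $\PP_x(\sigma_l\le t)\le e^{rt}\E_xe^{-r\sigma_l}\le e^{rt}b^l$.
\end{proof}

The word in (\ref{greedy}) does not depend continuously on the path. We therefore replace it by a partition of unity.

\begin{lemma}\label{partition}
For each $\tau>0$ there are continuous functions $\Theta_w:C([0,\tau],M)\to[0,1]$, indexed by all words, with $\sum_w\Theta_w=1$ and the following property. If $w$ goes from $i$ to $j$ and $\Theta_w(\omega)>0$, then $\omega_0\in K_i$, $\omega_\tau\in K_j$, the path $\omega$ follows $w$, and $|w|\le N_\tau(\omega)+1$.
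\end{lemma}

\begin{proof}
Put $\psi_w=\min\{1,(2-e_w/\rho)_+\}$. For each pair $(i,j)$, list the words from $i$ to $j$ in order of non-decreasing length, and set
\[
\Theta_w(\omega)=\theta_i(\omega_0)\,\theta_j(\omega_\tau)\,\psi_w(\omega)\prod_{w'\text{ before }w}\bigl(1-\psi_{w'}(\omega)\bigr).
\]
If $\theta_i(\omega_0)\theta_j(\omega_\tau)>0$, then by (\ref{greedy}) some word in the list, of length $N_\tau(\omega)+1$, has $\psi_w(\omega)=1$. All later terms vanish, and the sum over the list telescopes to $\theta_i(\omega_0)\theta_j(\omega_\tau)$. Summing over $i$ and $j$ gives $1$.
\end{proof}

We shall also code the heat kernel at time one.

\begin{lemma}\label{link}
There are positive numbers $c_l$ such that $S:=1+\sum_ve^{|v|}c_{|v|}<\infty$, the sum being over all words, and such that the following holds. If $a\in K_i$ and $b\in K_j$ lie in the same leaf, then some leafwise path from $a$ to $b$ follows a word $v$ from $i$ to $j$ with $p_1(a,b)\le c_{|v|}$.
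\end{lemma}

\begin{proof}
By compactness there is $\rho'>0$ such that $\dist_L<\rho'$ implies $\dist<\rho$. Applying (\ref{greedy}) to a minimising geodesic gives a word with $\dist_L(a,b)\ge\rho'(|v|-1)\ge0$. By (\ref{gauss}) we can take $c_l=C_0\exp(-\rho'^2(l-1)^2/C_0)$. There are $|I|^{l+1}$ words of length $l$, so $S$ is finite.
\end{proof}

\section{A time reversal estimate}\label{rev}

In this section invariant measures may exist. We fix $W\in\mathcal V$ and $\delta>0$, and write $u=\Div W$. The time reversal of a path $\omega$ is denoted by $\bar\omega$.

The Stratonovich integral of $W$ along a Brownian path is $\int u(X_r)\,dr$ plus a martingale. Under time reversal the Stratonovich integral changes sign, while $\int u(X_r)\,dr$ does not. The next lemma expresses this asymmetry by a continuous functional.

\begin{lemma}\label{arrow}
There are $s,\beta>0$ such that, for every positive integer multiple $\tau$ of $s$, there is a bounded continuous function $G:C([0,\tau],M)\to(0,\infty)$ with
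\begin{align}
\sup_x\E_xG&\le e^{-\beta\delta\tau/4},\label{G1}\\
G(\omega)G(\bar\omega)&=\exp\Bigl(2\beta\Bigl[\int_0^\tau u(\omega_r)\,dr-\tfrac34\delta\tau\Bigr]\Bigr).\label{G2}
\end{align}
\end{lemma}

\begin{proof}
Using the partition of unity and cut-off coordinate functions, write $W$ as a finite sum $\sum_lf_l\nabla g_l$ with $f_l,g_l\in C^{\infty,0}(M)$. The function
\[
F(x,x')=\tfrac12\sum_l\bigl(f_l(x)+f_l(x')\bigr)\bigl(g_l(x')-g_l(x)\bigr)
\]
is antisymmetric. Its Laplacian in $x'$ is continuous on $M\times M$ and equals $u(x)$ on the diagonal. By Dynkin's formula and (\ref{short}), both $\E_xF(x,X_s)$ and $\E_x\int_0^su(X_r)\,dr$ equal $su(x)+o(s)$, uniformly in $x$. Fix $s$ so that
\[
Y=\int_0^su(X_r)\,dr-F(X_0,X_s)
\]
satisfies $\E_xY\le\delta s/4$ for all $x$. Let $b>0$ bound $|Y|$, and put $\beta=\delta s/(2b^2)$. Hoeffding's lemma gives
\[
\E_xe^{\beta Y}\le\exp(\beta\delta s/4+\beta^2b^2/2)=e^{\beta\delta s/2}.
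\]
Define
\[
G(\omega)=\exp\Bigl(\beta\Bigl[\int_0^\tau u(\omega_r)\,dr-\sum_{l=1}^{\tau/s}F(\omega_{(l-1)s},\omega_{ls})-\tfrac34\delta\tau\Bigr]\Bigr).
\]
The Markov property gives (\ref{G1}), and the antisymmetry of $F$ gives (\ref{G2}).
\end{proof}

\begin{proposition}\label{key}
There are $\tau,\varepsilon>0$ and an integer $\ell\ge1$ such that, with $t_k=k(\tau+1)+1$,
\[
\PP_x\Bigl(X_{t_k}\in A_n(y,\varepsilon),\ \int_0^{t_k}u(X_r)\,dr\ge\delta t_k\Bigr)\le3VSe^{-k}
\]
for all $x\in M$, $i\in I$, $y\in T_i$, $k\ge1$ and $n\ge\ell k$.
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} The numbers $V$, $S$ and $\beta$ do not depend on $\tau$. Choose $\tau$ in Lemma \ref{arrow} so large that
\begin{equation}\label{tau}
\delta\tau\ge8\|u\|_\infty,\qquad 2VSe^{-\beta\delta\tau/4}\le e^{-1}.
\end{equation}
For a word $w$ starting at $j$, define a function on $T_j$ by
\[
Q_w(y')=\int_{\pi_j^{-1}(y')}\E_a[\Theta_wG]\,d\vol(a).
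\]
The integrand is continuous in $a\in M$ and vanishes outside $K_j$. Hence $Q_w$ is continuous with compact support, and so it is uniformly continuous. By (\ref{G1}), the sum of $Q_w(y')$ over the words starting at $j$ is at most $Ve^{-\beta\delta\tau/4}$. By Lemma \ref{partition},
\[
\|Q_w\|_\infty\le V\|G\|_\infty\sup_a\PP_a(N_\tau\ge|w|-1).
\]
Lemma \ref{tail}, with $b<1/(e|I|)$, therefore gives
\begin{equation}\label{Sprime}
S':=1+\sum_we^{|w|}\|Q_w\|_\infty<\infty .
\end{equation}
Let $Q_w^\varepsilon(y')$ be the supremum of $Q_w$ on the closed $\varepsilon$-ball about $y'$. By uniform continuity, (\ref{Sprime}) and dominated convergence, $\sum_w\|Q^\varepsilon_w-Q_w\|_\infty\to0$ as $\varepsilon\to0$. We can thus fix $\varepsilon\le\varepsilon_0$ such that
\begin{equation}\label{row}
\sum_{w\text{ starting at }j}Q_w^\varepsilon(y')\le2Ve^{-\beta\delta\tau/4}\le\frac1{eS}\qquad\text{for all $j$ and $y'\in T_j$.}
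\end{equation}
Finally take $\ell\ge1+\log(SS')$.

\emph{Step 2: the two directions of time.} Divide $[0,t_k]$ into $k+1$ intervals of length one, alternating with $k$ intervals of length $\tau$. Let $\omega^1,\dots,\omega^k$ be the pieces of $X$ on the latter. If $\int_0^{t_k}u(X_r)\,dr\ge\delta t_k$, then by (\ref{tau})
\[
\sum_{j=1}^k\int_0^\tau u(\omega^j_r)\,dr\ge\delta\tau k-2k\|u\|_\infty\ge\tfrac34\delta\tau k .
\]
By (\ref{G2}), one of the products $\prod_jG(\omega^j)$ and $\prod_jG(\bar\omega^j)$ is then at least $1$. The first has expectation at most $e^{-k}$, by (\ref{G1}), (\ref{tau}) and the Markov property. Writing $A=A_n(y,\varepsilon)$, it remains to show that
\begin{equation}\label{goal}
R:=\E_x\Bigl[1_A(X_{t_k})\prod_{j=1}^kG(\bar\omega^j)\Bigr]\le2VSe^{-k}.
\end{equation}

\emph{Step 3: a sum over itineraries.} Let $L$ be the leaf through $x$. Since its heat kernel is symmetric, the $\sigma$-finite measure $\mu=\int_L\PP_a\,d\vol(a)$ on paths of duration $\tau$ is invariant under time reversal. In the variables $a=X_{t_k}$ and $\zeta^j=\bar\omega^{k+1-j}$, we obtain
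\begin{equation}\label{reversed}
R=\int_{A\cap L}d\vol(a)\int\prod_{j=0}^kp_1(\zeta^j_\tau,\zeta^{j+1}_0)\prod_{j=1}^kG(\zeta^j)\,\mu(d\zeta^j),
\end{equation}
with the conventions $\zeta^0_\tau=a$ and $\zeta_0^{k+1}=x$.

Fix $i_*$ with $x\in K_{i_*}$. Call a tuple $\mathbf w=(v_0,w_1,v_1,\dots,w_k,v_k)$ \emph{admissible} if its entries concatenate to a word from $i$ to $i_*$ which is followed by some leafwise path from a point of $A$ to $x$. We write $|\mathbf w|$ and $\gamma_{\mathbf w}$ for the length and the holonomy of this word. By Lemma \ref{shadow} and the injectivity of $\gamma_{\mathbf w}$, every such path starts in the same plaque
\[
y_0(\mathbf w)=\gamma_{\mathbf w}^{-1}\pi_{i_*}(x)\in B_n(y,\varepsilon).
\]
For $1\le j\le k$ put $y_j(\mathbf w)=\gamma_{v_0w_1\cdots v_{j-1}}\,y_0(\mathbf w)$.

Insert $1=\sum_{w_j}\Theta_{w_j}(\zeta^j)$ in (\ref{reversed}) for each $j$. Whenever $\prod_j\Theta_{w_j}(\zeta^j)>0$, Lemmas \ref{partition} and \ref{link} supply leafwise paths from $\zeta^j_\tau$ to $\zeta_0^{j+1}$, following words $v_j$, such that $\mathbf w$ is admissible and $p_1(\zeta^j_\tau,\zeta^{j+1}_0)\le c_{|v_j|}$. For this tuple, $a$ lies in the plaque $y_0(\mathbf w)$ and $\zeta^j_0$ lies in the plaque $y_j(\mathbf w)$. We may therefore bound the product of heat kernels by the sum, over all $v_0,\dots,v_k$ making $\mathbf w$ admissible, of $\prod_jc_{|v_j|}$ times the indicator of these $k+1$ conditions. The integrals then separate, and
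\begin{equation}\label{sum}
R\le V\sum_{\mathbf w\text{ admissible}}\ \prod_{j=0}^kc_{|v_j|}\prod_{j=1}^kQ_{w_j}\bigl(y_j(\mathbf w)\bigr).
\end{equation}
Although $A\cap L$ may meet infinitely many plaques, no further sum over them is needed, since the itinerary determines the plaque.

\emph{Step 4: summation.} For the terms of (\ref{sum}) with $|\mathbf w|>n$, we insert the factor $e^{|\mathbf w|-n}\ge1$. Their total is at most
\[
Ve^{-n}S^{k+1}(S')^k\le VSe^{-k},
\]
by the choice of $\ell$. If $|\mathbf w|\le n$, Lemma \ref{shadow} shows that
\[
\hat y_j=\gamma_{v_0w_1\cdots v_{j-1}}\,y
\]
is defined and lies within $\varepsilon$ of $y_j(\mathbf w)$. Hence $Q_{w_j}(y_j(\mathbf w))\le Q^\varepsilon_{w_j}(\hat y_j)$. The gain is that $\hat y_j$ depends only on the entries which precede $w_j$. Enlarge the sum to all concatenable tuples for which the $\hat y_j$ are defined, and sum in the order $v_k,w_k,\dots,w_1,v_0$. Each $v_j$ contributes at most $S$, and each $w_j$ at most $1/(eS)$ by (\ref{row}). These terms therefore also total at most $VSe^{-k}$, which proves (\ref{goal}).
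\end{proof}

\section{Transverse regularity of harmonic measures}\label{reg}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $M$ be a compact lamination with no transverse invariant measure. There are $C,c,\varepsilon>0$ such that
\begin{equation}\label{mainest}
\PP_x\bigl(X_t\in A_n(y,\varepsilon)\bigr)\le C\bigl(e^{-cn}+e^{-ct}\bigr)
\end{equation}
for all $x\in M$, $i\in I$, $y\in T_i$ and $n,t\ge0$. Moreover the following hold for every harmonic measure $m$, with constants independent of $m$, $i$ and $y$.
\begin{enumerate}
\item For all $n$ we have $m_i(B_n(y,\varepsilon))\le Ce^{-cn}$.
\item If the holonomy is Lipschitz, there are $C',\alpha>0$ such that $m_i(B(y,r))\le C'r^\alpha$ for all $r>0$.
\item If the holonomy is H\"older, there are $C',\alpha>0$ such that $m_i(B(y,r))\le C'|\log r|^{-\alpha}$ for $0<r\le1/2$.
\end{enumerate}
\end{theorem}

\begin{proof}
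By Lemma \ref{duality}, choose $W$ with $\Div W\ge1$, and apply Proposition \ref{key} with $\delta=1$. The condition on the integral of $u$ is then automatic. Let
\[
k=\min\bigl\{\lfloor n/\ell\rfloor,\ \lfloor(t-1)/(\tau+1)\rfloor\bigr\}.
\]
If $k\ge1$, the Markov property at time $t-t_k$ bounds the left side of (\ref{mainest}) by $3VSe^{-k}$. If $k\le0$ this bound is trivial. This proves (\ref{mainest}). Integrating against $m$ and letting $t\to\infty$ gives the first item.

If the $\gamma_{ji}$ are $\Lambda$-Lipschitz with $\Lambda>1$, then
\begin{equation}\label{inclusion}
B(y,\varepsilon\Lambda^{-n})\subset B_n(y,\varepsilon).
\end{equation}
The second item follows with $\alpha=c/\log\Lambda$.

Suppose finally that the $\gamma_{ji}$ are $\vartheta$-H\"older with constant $\Lambda>1$, where $0<\vartheta<1$. A word of length at most $n$ maps points at distance $r\le1$ to points at distance at most $\Lambda^{1/(1-\vartheta)}r^{\vartheta^n}$. Hence $B(y,\exp(-C_1\vartheta^{-n}))\subset B_n(y,\varepsilon)$ for some constant $C_1$. The third item follows with $\alpha=c/\log(1/\vartheta)$.
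\end{proof}

\begin{remark}
By the first item, at least a constant times $e^{cn}$ Bowen balls of order $n$ are needed to cover the transversals. This recovers the positivity of entropy proved in \cite{GLW}.

The logarithmic modulus in the third item is of the right form. Suspend the action of the free group $F_2$ on its boundary over a surface of genus two, and put two infinite words at distance $\exp(-2^n)$ when their common prefix has length $n$. The holonomy is H\"older and has no invariant measure. The boundary is covered by $4\cdot3^{n-1}$ closed balls of radius $r=\exp(-2^n)$, so any probability measure gives one of them mass at least $\frac34|\log r|^{-\log_23}$.
\end{remark}

\begin{remark}\label{drift}
The theorem fails for general leafwise elliptic diffusions. Take $q=1$ in Example \ref{stable} and consider the generator $\Delta-bZ$ with $b>1$. A leaf associated with a closed geodesic is the quotient of the upper half-plane by a dilation, with $\xi=\infty$. There the generator is $z_2^2(\partial_1^2+\partial_2^2)+bz_2\partial_2$. The coordinate $v=z_1/z_2$ is a diffusion with generator
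\[
(1+v^2)\partial_v^2+(2-b)v\,\partial_v ,
\]
which has the integrable stationary density $(1+v^2)^{-b/2}$. By dilation invariance, $(1+v^2)^{-b/2}\,dv\,d\log z_2$ is a finite stationary measure on this single leaf. Its transverse marginals are atomic.
\end{remark}

When invariant measures exist, Proposition \ref{key} still gives information on individual harmonic measures.

\begin{theorem}\label{single}
Let $M$ be a compact lamination with Lipschitz holonomy, and let $m$ be a harmonic measure which is not completely invariant. Then there is $\alpha>0$ such that $m$ dominates a non-zero transversally $\alpha$-H\"older measure. If $m$ is ergodic, it is an increasing limit of such measures, and the $m_i$ vanish on all Borel sets of Hausdorff dimension less than $\alpha$.

In particular, a harmonic measure whose transverse marginals are carried by sets of Hausdorff dimension zero is completely invariant.
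\end{theorem}

\begin{proof}
By Lemma \ref{duality} there is $W\in\mathcal V$ such that $u=\Div W$ has $\int u\,dm=2\delta>0$. Let $\tau,\varepsilon,\ell$ be given by Proposition \ref{key}, and let $\PP$ be the law of the stationary process $(X_t)_{t\in\R}$ with marginal $m$. Consider the increasing events
\[
H_l=\Bigl\{\int_{-t_k}^0u(X_r)\,dr\ge\delta t_k\ \text{ for all }k\ge l\Bigr\}.
\]
By Birkhoff's theorem, the backward time averages of $u$ converge almost surely to a random variable of mean $2\delta$. Hence $\bigcup_lH_l$ has positive probability, and it has probability one if $m$ is ergodic.

Put $m^{(l)}=\PP(\{X_0\in\cdot\,\}\cap H_l)\le m$. Conditioning on $X_{-t_k}$ and applying the proposition gives
\[
m^{(l)}\bigl(A_{\ell k}(y,\varepsilon)\bigr)\le3VSe^{-k}\qquad\text{for all $y$ and all }k\ge l .
\]
By (\ref{inclusion}), $m^{(l)}$ is transversally $\alpha$-H\"older with $\alpha=1/(\ell\log\Lambda)$. It is non-zero for large $l$, and it increases to $m$ in the ergodic case. The assertions about dimension follow from the mass distribution principle.
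\end{proof}

\section{A sharp bound for conformal holonomy}\label{conf}

The exponents above come from compactness and are not explicit. We now suppose that the $T_i$ are open subsets of $\R^q$ and that the $\gamma_{ji}$ are conformal $C^1$ diffeomorphisms. For $q=1$ conformality is automatic.

Fix a transverse metric in the conformal class. This is a family of $C^{\infty,0}$ functions $\varphi_i$, defined on neighbourhoods of the $\overline U_i$, such that
\[
\varphi_i=\varphi_j+\log\|D\gamma_{ji}\|\circ\pi_i\qquad\text{on }U_i\cap U_j .
\]
The gradients $\nabla\varphi_i$ agree on overlaps and define $\eta\in\mathcal V$. The integral of $\eta$ along a leafwise path is the logarithm of the dilation of its holonomy. Set
\[
\kappa=\max_M|\eta|,\qquad \lambda=\sup_{W\in\mathcal V}\ \min_M\bigl(\Div W-|W|^2\bigr).
\]
The second expression is Barta's formula for the bottom of the spectrum, restricted to fields which are continuous on $M$. By Lemma \ref{duality} and scaling of $W$, we have $\lambda>0$ exactly when there is no transverse invariant measure.

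As in \cite{GKM}, we shall use the positivity of truncated energies. Here it is combined with an integration by parts on the plaques, which loses nothing in the constant.

\begin{theorem}\label{conformal}
Let $s>0$, and suppose that some $W\in\mathcal V$ satisfies
\begin{equation}\label{barta}
\Div W-|W|^2>\tfrac14s^2|\eta|^2\qquad\text{on }M .
\end{equation}
This is the case if $s\kappa<2\sqrt\lambda$. Then every harmonic measure satisfies
\[
\iint|y-y'|^{-s}\,dm_i(y)\,dm_i(y')<\infty\qquad\text{for all }i .
\]
In particular $m$ is transversally $s/2$-H\"older, and the $m_i$ vanish on sets of Hausdorff dimension less than $s$.
\end{theorem}

\begin{proof}
Normalise (\ref{local}) by $h_i(0,y)=1$. Harnack's inequality and the interior gradient estimate, applied in the larger flow boxes, show that $\log h_i$ and its first $z$-derivatives are bounded on $U_i$. In particular $\nu_i$ is finite. On almost every plaque of an overlap, $h_i/h_j$ is constant and equals the Radon--Nikodym derivative of $\gamma_{ji}^*\nu_j$ with respect to $\nu_i$. Thus $a=\nabla\log h_i$ is a bounded vector field, defined $m$-almost everywhere on $M$.

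\emph{Step 1: truncated energies.} For $N\ge1$ let
\[
f(\xi)=\frac{e^{s\xi}}{1+e^{2s(\xi-N)}},\qquad \Phi(r)=\int_\R\exp(-r^2e^{2\xi})f(\xi)\,d\xi .
\]
The kernel $\Phi$ is bounded, and it increases to $\frac12\Gamma(s/2)r^{-s}$ as $N\to\infty$. We have $(\log f)'(\xi)=-s\tanh(s(\xi-N))$, and so
\begin{equation}\label{scale}
\Phi(e^\varphi r)=\int_\R\exp(-r^2e^{2\xi})f(\xi-\varphi)\,d\xi\le e^{s|\varphi|}\Phi(r)\qquad(\varphi\in\R).
\end{equation}
For $(z,y)\in U_i$ define
\[
\Psi_i(z,y)=\int_{T_i}\Phi\bigl(e^{\varphi_i(z,y)}|y-y'|\bigr)h_i(z,y')\,d\nu_i(y'),
\]
and put $\Psi=\sum_i\theta_i\Psi_i$ and $E_N=\int\Psi\,dm$. The numbers $E_N$ are finite and increase with $N$.

We claim that for every $\epsilon>0$ there is $C_\epsilon$, independent of $N$, such that
\begin{equation}\label{compatible}
|\Psi_i-\Psi|\le\epsilon\Psi+C_\epsilon\qquad\text{on }K_i .
\end{equation}
Let $x\in K_i\cap K_j$ have coordinates $(z,y)$ in $U_i$ and $(\tilde z,\gamma y)$ in $U_j$, where $\gamma=\gamma_{ji}$. For $|y'-y|<r$ with $r$ small, the point $(z,y')$ lies in $U_j$, with coordinates $(\tilde z',\gamma y')$ say. On this ball $\gamma$ carries the measure $h_i(z,y')\,d\nu_i$ to $h_j(\tilde z',\gamma y')\,d\nu_j$. As $r\to0$, the ratios
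\[
\frac{h_j(\tilde z',\gamma y')}{h_j(\tilde z,\gamma y')}\qquad\text{and}\qquad\frac{e^{\varphi_j(x)}|\gamma y-\gamma y'|}{e^{\varphi_i(x)}|y-y'|}
\]
tend uniformly to $1$, the second by conformality. By (\ref{scale}), the part of $\Psi_i(x)$ with $|y'-y|<r$ is therefore at most $(1+\epsilon)\Psi_j(x)$ when $r$ is small. The remaining part is at most $Cr^{-s}$. Exchanging $i$ and $j$, and averaging with the weights $\theta_j(x)$, gives (\ref{compatible}).

If $E_N$ stays bounded, so does $\int_{K_i}\Psi_i\,dm$, and the energy is finite by monotone convergence. We assume from now on that $E_N\to\infty$ and seek a contradiction.

\emph{Step 2: integration by parts.} The function $g=\theta_i\Psi_i$ is $C^1$ with compact support on each plaque. Harmonicity of $h_i$ and the divergence theorem give
\[
\int\langle\nabla g,a\rangle\,dm=0,\qquad \int\bigl(\langle\nabla g,W\rangle+g\langle a,W\rangle+g\Div W\bigr)\,dm=0 .
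\]
Add these identities and sum over $i$. Since $\sum_i\nabla\theta_i=0$, the terms containing $\nabla\theta_i$ are $o(E_N)$ by (\ref{compatible}). Hence
\begin{equation}\label{ibp}
\sum_i\int\theta_i\Bigl(\langle\nabla\Psi_i,a+W\rangle+\Psi_i\bigl(\langle a,W\rangle+\Div W\bigr)\Bigr)dm=o(E_N).
\end{equation}

\emph{Step 3: symmetrisation.} In each box, identify tangent vectors with elements of $\R^d$ by an orthonormal frame which is continuous up to the boundary. For a function of $(z,y,\xi)$, a prime will now denote its value at $(z,y',\xi)$. Write $d\vol_y=J_i\,dz$, and set
\[
\chi_i=\theta_iJ_if(\xi-\varphi_i),\qquad b=\tfrac12\nabla\log f(\xi-\varphi_i)=\tfrac s2\tanh\bigl(s(\xi-\varphi_i-N)\bigr)\eta .
\]
Then $|b|\le s|\eta|/2$, and $b$ is uniformly continuous in $y$, uniformly in $z$, $\xi$ and $N$. On the disjoint union of the spaces $D_i\times T_i\times T_i\times\R$, consider the measures
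\begin{gather*}
d\Pi_0=\chi_i\,d\Sigma,\qquad d\Pi=\sqrt{\chi_i\chi_i'}\,d\Sigma,\\
\text{where}\quad d\Sigma=\exp(-|y-y'|^2e^{2\xi})\,h_ih_i'\,dz\,d\nu_i(y)\,d\nu_i(y')\,d\xi .
\end{gather*}
The mass of $\Pi_0$ is $E_N$. For fixed $r>0$, both $\Pi_0$ and $\Pi$ give mass $O(1)$ to the set $\{|y-y'|\ge r\}$. On its complement,
\[
\bigl|\chi_i-\sqrt{\chi_i\chi_i'}\bigr|\le\epsilon(r)\,1_{K_i}J_if(\xi-\varphi_i),
\]
where $\epsilon(r)\to0$ as $r\to0$, uniformly in $N$, because $\log f$ is $s$-Lipschitz. Since $\int_{K_i}\Psi_i\,dm=O(E_N)$, the total variation of $\Pi-\Pi_0$ is $o(E_N)$. Likewise, a bounded function which tends uniformly to zero with $|y-y'|$ has $\Pi$-integral $o(E_N)$.

Differentiate $\Psi_i$ using the integral in (\ref{scale}). This multiplies the integrand by $2b$ plus the gradient of $\log h_i(\cdot,y')$ for the metric of the plaque $y$. That gradient differs from $a'$ by a bounded quantity which tends uniformly to zero with $|y-y'|$. So (\ref{ibp}) becomes
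\begin{equation}\label{pair}
\int\Bigl(\langle a'+2b,a+W\rangle+\langle a,W\rangle+\Div W\Bigr)d\Pi=o(E_N).
\end{equation}

\emph{Step 4: completing the square.} The measure $\Pi$ is symmetric in $y$ and $y'$. Therefore
\[
\int\langle a,b\rangle\,d\Pi=\int\langle a',b'\rangle\,d\Pi=\int\langle a',b\rangle\,d\Pi+o(E_N).
\]
Put $v=a+W+b$. Using the last identity and the uniform continuity of $W$ and $b$, we rewrite (\ref{pair}) as
\[
\int\langle v,v'\rangle\,d\Pi+\int\bigl(\Div W-|W|^2-|b|^2\bigr)\,d\Pi=o(E_N).
\]
The first integral is non-negative, because the Gaussian kernel in $(y,y')$ is positive definite for each $z$ and $\xi$. By (\ref{barta}) and compactness, the second integrand is bounded below by a positive constant independent of $N$. As $\Pi$ has mass $(1+o(1))E_N$, this is a contradiction.

The energy is thus finite. The H\"older bound follows because $m_i(B(y,r))^2$ is at most $(2r)^s$ times the energy. The dimension bound is Frostman's energy criterion.
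\end{proof}

\begin{remark}[Optimality]
In Example \ref{stable}, use the visual metric from $z\in\mathbb H^{q+1}$ as the transverse metric. It equals $e^{-\mathfrak b_\xi(z)}$ times the round metric, so $\eta=-Z$ and $\kappa=1$. The field $W=qZ/2$ satisfies $\Div W-|W|^2=q^2/4$. Theorem \ref{conformal} therefore gives finite energy for every $s<q$. No non-zero measure on $\R^q$ has finite $q$-energy, so $2\sqrt\lambda/\kappa=q$ in this example. Hence, in every codimension, the factor $2$ in the energy bound cannot be increased and the strict inequality cannot be relaxed.
\end{remark}

\end{document}
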